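\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.3cm]{geometry}
\newcommand{\rr}{\mathbb R}
\newcommand{\hh}{\mathbb H}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\nh}{\nabla^{\mathbb H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ee}{\mathcal E}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Classical $t$-graphs of prescribed mean curvature]{Existence and optimal regularity of $t$-graphs of prescribed mean curvature in sub-Riemannian Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
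\subjclass{53C17, 49Q10, 53A10, 35H20}
\keywords{Prescribed mean curvature, Heisenberg group, interior regularity}

\begin{document}
\maketitle

\begin{abstract}
We prove that Giusti's condition is necessary and sufficient for the existence of classical $t$-graphs of prescribed mean curvature in the sub-Riemannian Heisenberg group $\hh^n$, $n\geq2$. This was known for the Riemannian approximations of $\hh^n$, and we show that it fails in the sub-Riemannian $\hh^1$. The proof rests on an interior regularity theorem: for $n\geq 2$ and mean curvature of class $C^{1,\gamma}$, every $BV$ minimizer is $C^{1,1}$, and $C^2$ off its characteristic set. The class $C^{1,1}$ is optimal already for minimal graphs. We also prove that solutions are unique up to vertical translations exactly on extremal domains.
\end{abstract}

\section{Introduction}

Let $\Om$ be a bounded Lipschitz domain in Euclidean space and let $H\in\lip(\Om)$. Giusti \cite{Giu} proved that $H$ is the mean curvature of some $C^2$ graph over $\Om$ if and only if
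\begin{equation}\tag{*}\label{G}
\Big|\int_AH\,dz\Big|<P(A)\qquad\text{whenever }A\subseteq\Om\text{ and }0<|A|<|\Om|,
\end{equation}
where $P$ is the perimeter. On smooth domains, he also showed that the graph is unique up to vertical translations precisely when $\Om$ is \emph{extremal}, that is,
\begin{equation}\tag{**}\label{GG}
\Big|\int_\Om H\,dz\Big|=P(\Om).
\end{equation}
Less regular domains are treated in \cite{LS}.

In the Heisenberg group $\hh^n$, the corresponding equation for the $t$-graph of a function $u$ on $\Om\subseteq\rr^{2n}$ is
\begin{equation}\tag{$\eps$-PMC}\label{pmc}
\divv\left(\frac{Du+X}{\sqrt{\eps^2+|Du+X|^2}}\right)=H,\qquad X(x,y)=(-y,x).
\end{equation}
The values $\eps>0$ correspond to a family of Riemannian metrics, and $\eps=0$ to their sub-Riemannian limit. Pozuelo and Verzellesi \cite[Theorem 1.1]{PV} proved that, for $\eps>0$ and $H\in\lip(\Om)\cap C^{1,\gamma}_{loc}(\Om)$, condition \eqref{G} is equivalent to the existence of a $C^2$ solution. Their interior gradient estimate depends on $\eps$. For $\eps=0$ they showed that \eqref{G} yields a locally bounded \emph{$H$-minimizer} \cite[Theorem 1.5]{PV}. By this we mean a function $u\in BV_{loc}(\Om)$ which minimizes
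\[
\int|Du+X|+\int Hu\,dz
\]
under compactly supported perturbations.

The regularity of $H$-minimizers is poorly understood, because at $\eps=0$ the equation is degenerate everywhere and singular where $Du+X=0$. For $H=0$, Serra Cassano and Vittone \cite{SV} proved that they are locally bounded. In $\hh^1$ they can be merely Lipschitz \cite{Rit}, or even discontinuous \cite{SV}. Lipschitz minimizers exist under conditions on the domain and on the boundary data \cite{CHY,PSTV}. For $n\geq2$ and $H=0$, Capogna, Citti and Manfredini \cite{CCM} proved that limits of uniformly Lipschitz Riemannian minimal intrinsic graphs are smooth. This gives the smoothness of certain minimal $t$-graphs near non-characteristic points, once a uniform Lipschitz bound is available. Such a bound was recently obtained by Giovannardi and Verzellesi \cite{GV} for a special family of graphs. As far as we know, even the continuity of general $H$-minimizers was open for $n\geq2$.

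We settle the case $\eps=0$. For $u\in C^1(\Om)$, let $\mathcal C_u=\{\eps^2+|Du+X|^2=0\}$ be the \emph{characteristic set}. We call $u$ a \emph{classical solution} if $|\mathcal C_u|=0$, $u\in C^2(\Om\setminus\mathcal C_u)$, and \eqref{pmc} holds in the sense of distributions in all of $\Om$. For $\eps>0$ this is the usual notion. For $\eps=0$, classical solutions are $H$-minimizers, by calibration.

\begin{theorem}\label{main}
Let $n\geq1$ and $\eps\geq0$, with $(n,\eps)\neq(1,0)$. Let $\Om\subseteq\rr^{2n}$ be a bounded Lipschitz domain and let $H\in\lip(\Om)\cap C^{1,\gamma}_{loc}(\Om)$ for some $\gamma\in(0,1)$. Then \eqref{pmc} has a classical solution in $\Om$ if and only if \eqref{G} holds.
\end{theorem}

The case $\eps>0$ is the theorem of \cite{PV}. Our contribution is the case $\eps=0$, which we derive from the following result. It involves no boundary conditions.

\begin{theorem}[Interior regularity]\label{reg}
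Let $n\geq2$, let $\Om\subseteq\rr^{2n}$ be open, let $H\in\lip_{loc}(\Om)$, and let $u\in BV_{loc}(\Om)$ be an $H$-minimizer.
\begin{itemize}
\item[(i)] $u\in C^{1,\beta}_{loc}(\Om)$ for all $\beta<1$, $|\mathcal C_u|=0$, and $u$ solves \eqref{pmc} with $\eps=0$ in the sense of distributions.
\item[(ii)] If $H\in C^{1,\gamma}_{loc}(\Om)$ for some $\gamma\in(0,1)$, then $u\in C^{1,1}_{loc}(\Om)\cap C^2(\Om\setminus\mathcal C_u)$.
\item[(iii)] If $H\in C^\infty(\Om)$, then $u\in C^\infty(\Om\setminus\mathcal C_u)$.
\end{itemize}
\end{theorem}

The proof proceeds through estimates for the Riemannian solutions, in the following steps.
\begin{itemize}
\item We prove a Sobolev inequality on the graph which is uniform in $\eps$ (Proposition \ref{sob}). It comes from a Hodge decomposition in the spirit of Rumin's complex \cite{Rum,BFP}, and it was suggested by Young's filling inequalities \cite{You}. Other Sobolev inequalities on hypersurfaces of Carnot groups appear in \cite{Mon}.
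\item We show that blow-up limits are indecomposable (Proposition \ref{nojump}), by reduction to the Euclidean theorem of Bombieri and Giusti \cite{BG}. As in \cite{BDM,BG}, these two facts give a weak Harnack inequality and a gradient bound.
\item We prove that $|Du+X|$ is comparable to its value at a point, on a ball whose radius is proportional to that value (Proposition \ref{harnack}). This is the source of the $C^{1,1}$ bound. The proof combines a Liouville argument modelled on Ecker and Huisken \cite{EH} with a De Giorgi iteration for the tilt, an idea of Bellettini \cite{Bel}.
\item On such balls, Caffarelli's compactness method \cite{Caf} gives Taylor expansions for the gradient (Proposition \ref{schauder}).
\end{itemize}
In particular, for $n\geq 2$ the gradient estimate of \cite[Theorem 1.2]{PV} does not deteriorate as $\eps\to0$.

\begin{theorem}[Uniform interior gradient estimates]\label{ige}
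Let $n\geq2$, let $\Om'\Subset\Om\subseteq\rr^{2n}$ be bounded open sets, and let $L>0$. There are positive constants $\eps_0,\beta_0,C$, depending only on $n,\Om,\Om',L$, with the following property. If $u\in C^\infty(\Om)$ solves \eqref{pmc} with $0<\eps\leq\eps_0$ and $\|u\|_{L^1(\Om)}+\|H\|_{C^1(\Om)}\leq L$, then
\[
|Du(z)|\leq C\qquad\text{and}\qquad|Du(z)-Du(z')|\leq C(|z-z'|+\eps)^{\beta_0}\qquad\text{for }z,z'\in\Om'.
\]
\end{theorem}

For $\eps>0$ and $\partial\Om$ of class $C^2$, extremality implies uniqueness \cite[Theorem 1.4]{PV}. For $\eps=0$ we obtain an equivalence, on Lipschitz domains.

\begin{theorem}\label{uniq}
In the setting of Theorem \ref{main}, let $n\geq2$, $\eps=0$, and assume \eqref{G}. The classical solution is unique up to vertical translations if and only if \eqref{GG} holds.
\end{theorem}

Finally, the range of Theorem \ref{main} and the class $C^{1,1}$ in Theorem \ref{reg} cannot be improved.

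\begin{theorem}\label{sharp}
Let $\eps=0$.
\begin{itemize}
\item[(i)] For every $n\geq2$ there is a classical solution with $H=0$ in the unit ball of $\rr^{2n}$ which is not of class $C^2$.
\item[(ii)] For $n=1$ and $H=1$ there is a bounded $C^{1,1}$ domain which satisfies \eqref{G} and carries no classical solution.
\end{itemize}
\end{theorem}

Section \ref{sec:pre} collects notation and known results. Section \ref{sec:geo} studies the geometry of Riemannian solutions, and Section \ref{sec:ige} contains the proof of Theorem \ref{ige}. Theorems \ref{main} and \ref{reg} are proved in Section \ref{sec:ex}, Theorem \ref{uniq} in Section \ref{sec:un}, and Theorem \ref{sharp} in Section \ref{sec:sharp}. The computations behind Sections \ref{sec:pre} and \ref{sec:geo} are carried out in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
Except in Theorem \ref{sharp}(ii), we assume from now on that $n\geq2$. We set $m=2n+1$ and $Q=2n+2$. Euclidean balls of $\rr^{2n}$ are denoted by $U_r(z)$, with $U_r=U_r(0)$. We write $J(x,y)=(-y,x)$, so that $X(z)=Jz$. Vector fields on $\rr^{2n}$ are identified with $1$-forms.

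\subsection{The Heisenberg group}
The group $\hh^n$ is $\rr^{2n}\times\rr$ with the law $(z,t)\cdot(z',t')=(z+z',t+t'-\la Jz,z'\ra)$ and the dilations $\delta_r(z,t)=(rz,r^2t)$. We use the left-invariant fields $T=\partial_t$ and $Z_i=\partial_i-(Jz)_iT$, $1\leq i\leq2n$, and we set $\nh=(Z_1,\dots,Z_{2n})$. Then $[Z_i,Z_k]=c_{ik}T$, where $c_{i,n+i}=-c_{n+i,i}=-2$ for $i\leq n$ and all other $c_{ik}$ vanish.

The norm $\|(z,t)\|=(|z|^4+4t^2)^{1/4}$ induces the distance $d(p,q)=\|p^{-1}\cdot q\|$, with balls $B_r(p)$ and $B_r=B_r(0)$. A sequence of functions with locally bounded horizontal variation converges in $L^1_{loc}$, up to a subsequence and additive constants \cite{GN}. For a finite positive measure $\lambda$ we set $I\lambda(p)=\int d(p,q)^{1-Q}d\lambda(q)$. By Fubini's theorem,
\begin{equation}\label{riesz}
\int_GI\lambda\leq C|G|^{1/Q}\lambda(\hh^n)\qquad\text{for every measurable }G\subseteq\hh^n.
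\end{equation}

\subsection{Known results}
We use the following facts.
\begin{itemize}
\item[(K1)] Let $F\subseteq\rr^{2n}$ be a non-trivial entire perimeter minimizer. Its boundary $\Sigma$ is a smooth minimal hypersurface outside a closed set of dimension at most $2n-8$ (empty for $n\leq3$), and $\mathcal H^{2n-1}(\Sigma\cap U_r(z))\leq Cr^{2n-1}$ \cite{Giu2}. The regular part of $\Sigma$ is connected \cite[Theorem 1]{BG}. If $b$ is the norm of the second fundamental form and $\kappa=2/(2n-1)$, then $\frac12\Delta_\Sigma b^2\geq(1+\kappa)|\nabla_\Sigma b|^2-b^4$ on $\{b>0\}$ \cite{SSY}.
\item[(K2)] Let $\Om$ be a bounded Lipschitz domain, let $H\in\lip(\Om)$ and assume \eqref{G}. The Euclidean solution of \cite{Giu} provides a field $V\in C^1(\Om;\rr^{2n})$ with $|V|<1$ and $\divv V=H$. If \eqref{GG} fails, then $H/(1-\delta)$ satisfies \eqref{G} for some $\delta>0$ \cite[Lemma 1.1]{Giu}.
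\item[(K3)] If $\Om$ is a bounded Lipschitz domain and $A\subseteq\Om$ has finite perimeter, there are Lipschitz functions $0\leq g_j\leq1$, compactly supported in $\Om$, with $g_j\to\chi_A$ in $L^1$ and $\int|Dg_j|\to P(A)$. This is the standard interior approximation in $BV$.
\item[(K4)] Let $U$ be a ball of radius $\rho$, let $H,\varphi\in C^\infty(\overline U)$ with $\rho\sup|H|\leq1$, and let $\eps>0$. Then \eqref{pmc} has a solution $u\in C^2(\overline U)\cap C^\infty(U)$ with $u=\varphi$ on $\partial U$ \cite[Theorem 1.3]{PV}. It is unique, by the comparison principle.
\end{itemize}
By \emph{De Giorgi's iteration} we mean the following fact: if $Y_{i+1}\leq C^{i+1}Y_i^{1+\delta}$ and $Y_0$ is small in terms of $C$ and $\delta>0$, then $Y_i\to0$.

\subsection{Two consequences of the assumption $n\geq2$}
The first lemma says that a $1$-form with small differential is close to an exact form. It is proved in Section \ref{sec:proofs}.

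\begin{lemma}\label{hodge}
Let $\mu_0,\dots,\mu_{2n}$ be compactly supported finite measures on $\hh^n$. Suppose that
\[
\beta_{ik}=Z_i\mu_k-Z_k\mu_i-c_{ik}\mu_0\qquad\text{and}\qquad\beta_{i0}=Z_i\mu_0-T\mu_i\qquad(1\leq i,k\leq2n)
\]
are finite measures. Then there are functions $\psi,\mathcal R_0,\dots,\mathcal R_{2n}\in L^1_{loc}$ with $\mu_l=Z_l\psi+\mathcal R_l$ for $l\geq1$, $\mu_0=T\psi+\mathcal R_0$, and
\[
|\psi|\leq C\sum_{i\geq1}I|\mu_i|,\qquad|\mathcal R_l|\leq C\sum_{i,k\geq1}I|\beta_{ik}|\quad(l\geq1),\qquad|\mathcal R_0|\leq C\sum_{i\geq1}I|\beta_{i0}|.
\]
\end{lemma}

The second lemma is a form of the non-integrability argument used in \cite{CHY,CH}.

\begin{lemma}\label{rigid}
Let $u_j,g_j$ be locally Lipschitz on a domain of $\rr^{2n}$. If $g_j\to g$ and $Dg_j\wedge(Du_j+X)\to0$ in $L^1_{loc}$, then $g$ is constant.
\end{lemma}
\begin{proof}
Let $\xi_j=Du_j+X$ and $\omega=dX=2\sum dx_i\wedge dy_i$. Then $d(g_j\xi_j)=dg_j\wedge\xi_j+g_j\omega$. Applying $d$ and passing to the limit gives $dg\wedge\omega=0$. For $n\geq2$, the wedge product with $\omega$ is injective on $1$-forms.
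\end{proof}

\section{Geometry of $t$-graphs}\label{sec:geo}

\subsection{Basic identities}
In this section and the next, $u$ is a smooth solution of \eqref{pmc} with $\eps>0$. We denote its graph by $S$ and its subgraph by $E$, and we set
\[
\xi=Du+X,\quad W=\sqrt{\eps^2+|\xi|^2},\quad\alpha=\frac1W,\quad N=\alpha\xi,\quad w=\log W,\quad v=Du-X.
\]
Functions on $S$ are identified with functions of $z$. We equip $S$ with the measure $\sigma=W\,dz$, so that $\nh\chi_E=N\sigma$ and $T\chi_E=-\alpha\sigma$. With $\Pi=\mathrm{Id}-N\otimes N$, we define
\[
V^\top=\Pi^{1/2}V,\qquad\nabla f=(Df)^\top,\qquad\divv_SV=\alpha\divv(WV^\top),\qquad\Delta_S=\divv_S\nabla.
\]
Thus $-\divv_S$ is the adjoint of $\nabla$ in $L^2(\sigma)$.

Let $\zeta$ and $V$ be smooth on $\hh^n$, with values in $\rr$ and $\rr^{2n}$ respectively. Let $\nu$ be the gradient of a smooth function of $z$, and set $h=\alpha|\Pi^{1/2}D^2u\,\Pi^{1/2}|$. In Section \ref{sec:proofs} we check that
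\begin{gather}
|\nabla\zeta-(\nh\zeta)^\top|\leq\eps|T\zeta|,\label{i1}\\
\divv_S(V^\top)=\tr(\Pi\nh V)-\la HN+2\alpha JN,V\ra+\eps^2\alpha\la N,TV\ra,\label{i2}\\
\divv_S(\alpha^2\nabla v_k)=\alpha\,\partial_kH,\label{i3}\\
\Delta_Sw=|\nabla w|^2+4\alpha\la JN,\nabla w\ra+(2n+2|N|^2)\alpha^2+h^2+\la N,DH\ra,\label{i4}\\
h^2\geq2\textstyle\sum_i\la\nabla N_i,\nabla\nu_i\ra-|D\nu|^2.\label{i5}
\end{gather}
Identity \eqref{i4} is the Jacobi equation of \cite[(1.5)]{PV}, written for $\log W$. Since $n\geq2$ and $4\alpha|N||\nabla w|\leq\frac45|\nabla w|^2+5|N|^2\alpha^2$, it gives
\begin{equation}\label{jac}
\Delta_Sw\geq\tfrac15|\nabla w|^2+\alpha^2-|DH|.
\end{equation}
Testing \eqref{jac} with $\alpha^\delta f^2$, for a compactly supported Lipschitz $f$, we get
\begin{equation}\label{hardy}
\int\alpha^\delta\big(\alpha^2+|\nabla w|^2\big)f^2d\sigma\leq C\int\alpha^\delta\big(|\nabla f|^2+|DH|f^2\big)d\sigma,\qquad0\leq\delta\leq\tfrac1{10}.
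\end{equation}

The field $\mathcal N=\sum N_iZ_i-\eps^2\alpha T$, extended vertically, has divergence $H$ and satisfies $\mathcal N\chi_E=\sigma$. Hence
\begin{equation}\label{cal}
\int\zeta\,d\sigma=-\int_E(\mathcal N\zeta+H\zeta)\qquad\text{for compactly supported }\zeta.
\end{equation}

\subsection{Rescalings and blow-up limits}
For $p=(z_0,u(z_0))$ and $r>0$, the set $\delta_{1/r}(p^{-1}\cdot S)$ is the graph of a function $u_{p,r}$. It solves \eqref{pmc} with parameter $\eps/r$ and source $rH(z_0+r\,\cdot)$. Under this rescaling, $\xi$ and $W$ are divided by $r$, and $\sigma$ by $r^m$.

\begin{definition}
Let $\Lambda\geq1$. A smooth solution is \emph{$\Lambda$-normalized} if it is defined on $U_\Lambda$, $u(0)=0$, $0<\eps\leq1/\Lambda$ and $|H|+|DH|\leq1/\Lambda$. A \emph{blow-up sequence} is a sequence of $\Lambda_j$-normalized solutions with $\Lambda_j\to\infty$.
\end{definition}

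For normalized solutions we use cut-off functions of $\|p\|$. Between two radii $\frac12\leq R<R'$ they satisfy $|\nabla\zeta|\leq C/(R'-R)$, by \eqref{i1}. From \eqref{cal} we obtain
\begin{equation}\label{upper}
\sigma(B_R)\leq CR^m\qquad\text{for }1\leq R\leq\Lambda/2.
\end{equation}

\begin{lemma}\label{limit}
Along a subsequence of any blow-up sequence, $\chi_{E_j}\to\chi_E$ in $L^1_{loc}(\hh^n)$ and $\sigma_j\rightharpoonup\sigma:=|\nh\chi_E|$, where $T\chi_E\leq0$. As $s\to\pm\infty$, the functions $\chi_E(z,t+s)$ converge to $\chi_{F_\pm}(z)$, and their horizontal variations converge weakly to $|D\chi_{F_\pm}|\otimes dt$. The sets $F_\pm$ minimize the perimeter in $\rr^{2n}$.
\end{lemma}
\begin{proof}
By \eqref{upper} we may assume that $\chi_{E_j}\to\chi_E$, $\sigma_j\rightharpoonup\sigma\geq|\nh\chi_E|$ and $N_j\rightharpoonup^*N_\infty$. Here $|N_\infty|\leq1$ and $\divv N_\infty=0$. By \eqref{cal},
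\[
\int\zeta\,d\sigma=-\int_E\la N_\infty,\nh\zeta\ra.
\]
On the other hand, mollifying $N_\infty$ shows that
\[
-\int_{E'}\la N_\infty,\nh\zeta\ra\leq\int\zeta\,d|\nh\chi_{E'}|
\]
for every set $E'$ and every test function $\zeta\geq0$. Hence $\sigma=|\nh\chi_E|$. The same argument applies to the vertical translates of $E$. It gives the convergence of their variations, and the identity $\int\zeta\,d|D\chi_{F_\pm}|=-\int_{F_\pm}\la N_\infty,D\zeta\ra$ for $\zeta=\zeta(z)$. Thus $N_\infty$ calibrates $F_\pm$.
\end{proof}

\subsection{The Sobolev inequality}
Let $f$ be a compactly supported smooth function on $S$, and set $\mu_i=fZ_i\chi_E$ and $\mu_0=fT\chi_E$. Then $(\beta_{ik})=\alpha(Df\wedge\xi)\sigma$ and $(\beta_{i0})=-\alpha Df\,\sigma$. Since $|Df\wedge\xi|^2+\eps^2|Df|^2=W^2|\nabla f|^2$, Lemma \ref{hodge} gives
\begin{equation}\label{dec}
\begin{gathered}
f\nh\chi_E=\nh\psi+\mathcal R,\qquad fT\chi_E=T\psi+\mathcal R_0,\\
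|\psi|\leq CI(|f|\sigma),\qquad|\mathcal R|+\eps|\mathcal R_0|\leq CI(|\nabla f|\sigma).
\end{gathered}
\end{equation}
By approximation, this also holds for $f\in BV$, with $|\nabla f|\sigma$ understood as a measure.

Consider an open set of $\hh^n$ in which $f$ is a characteristic function on $S$. There, \eqref{dec} shows that $\psi$ is a Euclidean $BV_{loc}$ function with no Cantor part, and that \emph{all its jumps have size one}.

\begin{proposition}\label{sob}
There are $\Lambda_0$ and $C$, depending only on $n$, such that every $\Lambda_0$-normalized solution satisfies
\[
\|f\|_{L^{m/(m-1)}(\sigma)}\leq C\int(|\nabla f|+|f|)\,d\sigma\qquad\text{for all }f\in\lip_c(S\cap B_1).
\]
\end{proposition}
\begin{proof}
By the coarea formula, it suffices to treat $f=\chi_A$, where $A\Subset S\cap B_1$ is smooth. Let $\psi$ be as in \eqref{dec}, and let $G=\{|\psi|>1/4\}$. By \eqref{upper} and \eqref{dec}, $G\subseteq B_{\Lambda_0/2}$ if $\Lambda_0$ is large. By \eqref{riesz}, $|G|\leq C|G|^{1/Q}\sigma(A)$, that is, $|G|^{1/Q}\leq C\sigma(A)^{1/m}$.

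Fix a smooth function $\Theta$ on $\rr$ with $\Theta(s+1)=\Theta(s)+1$ and $\Theta=0$ on $[-\frac14,\frac14]$. The function $\Theta(\psi)$ vanishes outside $G$ and has the same jumps as $\psi$. The chain rule in $BV$ \cite[Theorem 3.96]{AFP} therefore gives
\[
\mathcal N\Theta(\psi)=\chi_A\sigma-\Theta'(\psi)\big(\la N,\mathcal R\ra-\eps^2\alpha\mathcal R_0\big).
\]
The integral of the left-hand side is $-\int H\Theta(\psi)$. Using \eqref{riesz} once more,
\[
\sigma(A)\leq C\int_G\big(|\psi|+|\mathcal R|+\eps|\mathcal R_0|\big)\leq C\sigma(A)^{1/m}\Big(\sigma(A)+\int|\nabla\chi_A|\,d\sigma\Big).\qedhere
\]
\end{proof}

As usual, it follows that $\|f\|^2_{L^{2^*}(\sigma)}\leq C\int(|\nabla f|^2+f^2)d\sigma$, with $2^*=2m/(m-2)$.

Next, let $r_i=\frac12+2^{-i-1}$ and $Y_i=\sigma(B_{r_i})$. Applied to cut-off functions, Proposition \ref{sob} gives $Y_{i+1}^{(m-1)/m}\leq C2^iY_i$. Since $\sigma(B_{1/2})>0$, De Giorgi's iteration shows that
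\begin{equation}\label{lower}
\sigma(B_1)\geq c(n)>0\qquad\text{for every $\Lambda_0$-normalized solution.}
\end{equation}

We also need a weighted inequality. Let $\tilde\sigma=(1+\alpha^2)\sigma$, $\delta=\frac1{10}$, $\vartheta=\frac2{2+\delta}$ and $p_0=2\vartheta+2^*(1-\vartheta)>2$. By H\"older's inequality,
\[
\int|f|^{p_0}d\tilde\sigma\leq C\Big(\int(1+\alpha^{2+\delta})f^2d\sigma\Big)^\vartheta\Big(\int|f|^{2^*}d\sigma\Big)^{1-\vartheta}.
\]
Together with \eqref{hardy}, this yields
\begin{equation}\label{wsob}
\|f\|^2_{L^{p_0}(\tilde\sigma)}\leq C\int(|\nabla f|^2+f^2)\,d\tilde\sigma\qquad\text{for all }f\in\lip_c(S\cap B_1).
\end{equation}

\subsection{Indecomposability}
The next statement takes the place of a Poincar\'e inequality.

\begin{proposition}\label{nojump}
Consider a blow-up sequence and smooth functions $f_j$ on $S_j\cap B_{\Lambda_j}$. If $\int_{B_R}|\nabla f_j|\,d\sigma_j\to0$ for every $R$, then
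\[
\min\big\{\sigma_j(B_1\cap\{f_j\leq0\}),\ \sigma_j(B_1\cap\{f_j\geq1\})\big\}\to0.
\]
\end{proposition}
\begin{proof}
Suppose that both measures stay bounded away from zero along a subsequence as in Lemma \ref{limit}. By the coarea formula there are $R_j\to\infty$, with $R_j\leq\Lambda_j/2$, and regular values $s_j\in(0,1)$ such that $A_j=\{f_j>s_j\}$ satisfies $\int_{B_{R_j}}|\nabla\chi_{A_j}|\,d\sigma_j\to0$.

Apply \eqref{dec} to $f=\zeta_j\chi_{A_j}$, where $\zeta_j$ is a cut-off between $B_{R_j/2}$ and $B_{R_j}$. Call the resulting functions $\psi_j$ and $\mathcal R^j$. By \eqref{upper}, the term containing $\nabla\zeta_j$ contributes $O(1/R_j)$ to $\mathcal R^j$ on bounded sets. Hence $\mathcal R^j\to0$ in $L^1_{loc}$, by \eqref{riesz}. Up to constants and a subsequence, $\psi_j\to\psi$ in $L^1_{loc}$ and $\chi_{A_j}\nh\chi_{E_j}\rightharpoonup\nh\psi$.

In $B_{R_j/2}$ the jumps of $\psi_j$ have size one, so $|\nh e^{2\pi i\psi_j}|=2\pi|\mathcal R^j|$ there. Thus $e^{2\pi i\psi}$ is constant, and we may assume that $\psi$ is integer valued. Moreover, $\beta_{1,n+1}$ tends to zero locally, so $\chi_{A_j}T\chi_{E_j}\rightharpoonup T\psi$. Therefore both $\psi$ and $\psi'=\chi_E-\psi$ are non-increasing in $t$.

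Let $\sigma'$ and $\sigma''$ be weak limits of $\chi_{A_j}\sigma_j$ and $(1-\chi_{A_j})\sigma_j$. Both are non-zero. We have $|\nh\psi|\leq\sigma'$, $|\nh\psi'|\leq\sigma''$ and $\sigma'+\sigma''=|\nh\chi_E|$. By the triangle inequality, both inequalities are equalities. Hence $\psi$ and $\psi'$ are non-constant, and $|\nh\psi|+|\nh\psi'|=|\nh\chi_E|$.

Let $\psi_\pm(z)$ and $\psi'_\pm(z)$ be the limits as $t\to\pm\infty$. They are finite, because $\psi$ and $\psi'$ vary by at most $1$ on each vertical line. By Lemma \ref{limit} and lower semicontinuity,
\[
\psi_\pm+\psi'_\pm=\chi_{F_\pm},\qquad|D\psi_\pm|+|D\psi'_\pm|\leq|D\chi_{F_\pm}|.
\]
So $\psi_\pm$ is locally constant off $\partial F_\pm$. Its jump across the regular part of $\partial F_\pm$ is locally constant, with values in $\{0,1\}$. By the connectedness in (K1), for each sign one of $\psi_\pm,\psi'_\pm$ is constant.

By symmetry, and after adding integers, we may assume that $\psi_+=0$. Then $\psi\geq0$ and $\psi'\geq\psi'_+=\chi_{F_+}\geq0$. Hence $\psi$ and $\psi'$ are the characteristic functions of two disjoint sets of positive measure. The same is then true of $\psi_-$ and $\psi'_-$, so neither of them is constant. This is a contradiction.
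\end{proof}

\section{Interior gradient estimates}\label{sec:ige}

In the next two lemmas, $a$, $\mathbf F$ and $f$ are bounded measurable coefficients, with $K^{-1}\leq a\leq K$. Equations and inequalities are understood in the weak sense.

\begin{lemma}\label{growth}
Given $K\geq1$ and $\eta>0$, there are $\Lambda\geq\Lambda_0$ and $C$ with the following property. Let $u$ be $\Lambda$-normalized, let $|\mathbf F|\leq K$, and let $g$ be smooth with
\[
\divv_S(a\nabla g+\mathbf F)\geq K^{-1}|\nabla g|^2-K\qquad\text{in }S\cap B_\Lambda.
\]
If $\sigma(B_1\cap\{g\leq0\})\geq\eta$, then $g\leq C$ on $S\cap B_{1/2}$.
\end{lemma}
\begin{proof}
Testing with the square of a cut-off function gives $\int_{B_R}|\nabla g|^2d\sigma\leq C(K)R^m$ for $1\leq R\leq\Lambda/4$. Testing with $G\zeta^2$, where $G=\min\{(g-k)_+,1\}$, gives
\[
\int|\nabla G|^2\zeta^2d\sigma\leq C(K)\int_{\{g>k\}}(\zeta^2+|\nabla\zeta|^2)\,d\sigma.
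\]
By the Sobolev inequality, the numbers $Y_i=\sigma(B_{r_i}\cap\{g>k+1-2^{-i}\})$ satisfy $Y_{i+1}^{2/2^*}\leq C16^iY_i$. So there is $\eta_0=\eta_0(n,K)>0$ such that $\sigma(B_1\cap\{g>k\})\leq\eta_0$ implies $g\leq k+1$ on $S\cap B_{1/2}$.

If the lemma failed, there would be a blow-up sequence and functions $g_j$ as in the statement with $\sup_{B_{1/2}}g_j>j+1$. Then $\sigma_j(B_1\cap\{g_j>j\})>\eta_0$, and $f_j=g_j/j$ would contradict Proposition \ref{nojump}.
\end{proof}

\begin{lemma}\label{holder}
Let $u$ be $1$-normalized and let $g$ be smooth, with $\divv_S(a\nabla g+\mathbf F)=f$ in $S\cap B_1$. There are $\gamma_0\in(0,1)$ and $C$, depending only on $n$ and $K$, such that
\[
|g(p)-g(q)|\leq C(d(p,q)+\eps)^{\gamma_0}\big(\sup|g|+\sup|\mathbf F|+\sup|f|\big)\qquad\text{for }p,q\in S\cap B_{1/2}.
\]
\end{lemma}
\begin{proof}
Take $\Lambda$ from Lemma \ref{growth}, with $2K+1$ in place of $K$ and with $\eta$ equal to half the constant in \eqref{lower}. For $\Lambda\eps\leq r\leq1/(2\Lambda)$, the solution $u_{p,r}$ is $\Lambda$-normalized.

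Let $\omega$ be the oscillation of $g$ on $S\cap B_{\Lambda r}(p)$, and let $\tau>r\sup|\mathbf F|+r^2\sup|f|$. Up to a sign and a constant, $0\leq g\leq\omega$ on this set, and $g\geq\omega/2$ on at least half of $S\cap B_r(p)$. After rescaling, the function $\hat g=\log\frac{\omega/2+\tau}{g+\tau}$ satisfies
\[
\divv_S(a\nabla\hat g+\hat{\mathbf F})\geq a|\nabla\hat g|^2-|\nabla\hat g|-1,\qquad|\hat{\mathbf F}|\leq1.
\]
By Lemma \ref{growth}, $g+\tau\geq c\,\omega$ on $S\cap B_{r/2}(p)$. So the oscillation of $g$ on this set is at most $(1-c)\omega+\tau$. Iterating down to the scale $\Lambda\eps$ proves the lemma.
\end{proof}

\begin{proof}[Proof of the first estimate in Theorem \ref{ige}]
We may assume that $\Om=U_{3\rho}(z_0)$ and $\Om'=U_\rho(z_0)$. Multiply $W\leq\eps+\la N,Du+X\ra$ by a cut-off function and integrate by parts. This bounds $\int W\,dz$ on compact subsets. Then \eqref{hardy}, with $\delta=0$, gives
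\begin{equation}\label{ww}
\int_{U_{2\rho}(z_0)}(W+W^{-1})\,dz\leq C.
\end{equation}
Hence $\lambda^{-1}\leq W\leq\lambda$ on half of $\Om'$, for a controlled constant $\lambda$. In particular, $\sigma(\Om'\cap\{W\leq\lambda\})\geq c$.

Let $r$ be small and let $\eps\ll r$. Let $\{p_i\}$ be a maximal $r/4$-separated subset of the graph over $\overline{\Om'}$. By \eqref{lower} and \eqref{ww}, it has at most $Cr^{-m}$ points. So there is $\eta>0$, \emph{independent of $r$}, such that
\[
\sigma(B_r(p_i)\cap\{W\leq\lambda\})\geq\eta r^m\ \text{ for some }i,\qquad\sigma(B_{r/2}(p_k))\geq\eta r^m\ \text{ for all }k.
\]
Take $\Lambda$ from Lemma \ref{growth}, with this $\eta$ and $K=5$. Then fix $r$ and $\eps_0$ so small that all the rescalings used are $\Lambda$-normalized.

By \eqref{jac}, Lemma \ref{growth} applies to $w-\log\lambda$ and gives $W\leq C\lambda$ on $B_{r/2}(p_i)$. If $d(p_i,p_k)<r/2$, then $B_{r/2}(p_i)\subseteq B_r(p_k)$, so the lemma gives $W\leq C^2\lambda$ on $B_{r/2}(p_k)$. The graph over $\overline{\Om'}$ is connected and is covered by the balls $B_{r/4}(p_k)$. Hence it is exhausted after at most $Cr^{-m}$ steps.
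\end{proof}

The following Harnack inequality is the key to $C^{1,1}$ regularity.

\begin{proposition}\label{harnack}
For every $L\geq1$ there is $K=K(n,L)\geq2L$ with the following property. Let $u$ be $1$-normalized, with $W\leq L$ on $S\cap B_1$, and suppose that $\varrho:=W(0)\geq K^2\eps$. Then
\[
\varrho/K\leq W\leq K\varrho\qquad\text{on }S\cap B_{\varrho/(2K)}.
\]
\end{proposition}
\begin{proof}
Let $r$ be the largest radius in $(0,\frac12]$ such that $\max_{S\cap\overline B_r}W\geq Kr$. For $K>2L$ we have $\varrho/K\leq r\leq L/K$, and the maximum equals $Kr$. It suffices to prove that $W\geq r$ on $S\cap B_{r/2}$ when $K$ is large. Indeed, this gives $r\leq\varrho$, and the statement follows.

Suppose that this fails along a sequence $K_j\to\infty$. Rescaling by the corresponding radii, we obtain a blow-up sequence such that
\begin{equation}\label{pick}
\max_{S_j\cap\overline B_1}W_j=K_j,\qquad W_j\leq K_jR\ \text{ on }S_j\cap B_R\ \ (1\leq R\leq\Lambda_j),\qquad\inf_{S_j\cap B_{1/2}}W_j<1.
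\end{equation}

\emph{Step 1. The limit is a cylinder.}
By \eqref{jac} and Lemma \ref{growth} at scale $R$, for all $R>2$ and $\eta>0$ there is $c>0$ such that
\begin{equation}\label{big}
\sigma_j(B_R\cap\{W_j\leq cK_j\})<\eta\qquad\text{for large }j.
\end{equation}
Hence $\alpha_j\to0$ locally in measure. By \eqref{hardy}, applied first with $\delta=0$ and then with $\delta=\frac1{10}$, the functions $\nabla w_j$ are locally bounded in $L^2(\sigma_j)$, and the functions $\alpha_j$ in $L^{2+1/10}(\sigma_j)$. So $\alpha_j\to0$ locally in $L^2(\sigma_j)$.

It follows that the limit in Lemma \ref{limit} is $E=F\times\rr$, where $F$ is an entire perimeter minimizer. It is non-trivial, by \eqref{lower}.

Let $\Sigma$ and $b$ be as in (K1), and let $\nu$ be the inner unit normal. Extend $\nu$ and $b$ to a tubular neighborhood $\mathcal U$ of the regular part of $\Sigma$, as constants along normal lines. Then $\nu$ is a gradient, $b^2$ is smooth and $b$ is locally Lipschitz. We have $\sigma_j\rightharpoonup\sigma$, $N_j\sigma_j\rightharpoonup\nu\sigma$ and $|N_j-\nu|^2\leq2-2\la N_j,\nu\ra$. Hence $N_j-\nu$ and $\dist(z,\Sigma)$ tend to zero in $L^2(\sigma_j)$ on compact subsets of $\mathcal U\times\rr$.

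\emph{Step 2. An integral inequality.}
We drop the index $j$. We write $o(1)$ for numbers tending to zero, and for functions tending to zero in $L^1(\sigma_j)$ on compact subsets of $\mathcal U\times\rr$. By \eqref{i4} and \eqref{i5}, and by \eqref{i2} and (K1) respectively,
\begin{gather}
\Delta_Sw\geq|\nabla w|^2+b^2+2\textstyle\sum_i\la\nabla(N_i-\nu_i),\nabla\nu_i\ra+o(1),\label{A}\\
\tfrac12\Delta_Sb^2\geq(1+\kappa)|\nabla b|^2-b^4+o(1)\qquad\text{on }\{b>0\}.\label{B}
\end{gather}
Fix an integer $q\geq1$ with $4\kappa(q+1)>m^2$, and set
\[
G=\min\big\{b^{q+m}(W/K_j)^q,\,1\big\},\qquad\mathbf x=\nabla b,\qquad\mathbf y=b\nabla w.
\]
Almost everywhere we have $b\nabla G=G(p'\mathbf x+q'\mathbf y)$, where $(p',q')$ is either $(q+m,q)$ or $(0,0)$.

Let $\zeta\in C^1_c(\mathcal U\times\rr)$. We test \eqref{A} with $\Phi=b^2G\zeta^2$ and \eqref{B} with $G\zeta^2$. The sum in \eqref{A} contributes
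\[
-2\sum_i\int(N_i-\nu_i)\big(\Phi\Delta_S\nu_i+\la\nabla\Phi,\nabla\nu_i\ra\big)d\sigma.
\]
This is $o(1)$, because $\Phi$ is bounded, while $\Delta_S\nu_i$ and $\nabla\Phi$ are bounded in $L^2$. We obtain
\begin{align*}
\int G\zeta^2\big[b^4+(q'+1)|\mathbf y|^2+(p'+2)\la\mathbf x,\mathbf y\ra\big]d\sigma&\leq-2\int Gb\zeta\la\nabla\zeta,\mathbf y\ra d\sigma+o(1),\\
\int G\zeta^2\big[-b^4+(p'+1+\kappa)|\mathbf x|^2+q'\la\mathbf x,\mathbf y\ra\big]d\sigma&\leq-2\int Gb\zeta\la\nabla\zeta,\mathbf x\ra d\sigma+o(1).
\end{align*}
The sum of the two quadratic forms in $(\mathbf x,\mathbf y)$ has discriminant $(p'-q')^2-4\kappa(q'+1)$, which is negative in both cases. So the sum remains positive definite if we first multiply the first inequality by a number slightly larger than $1$. By Young's inequality,
\begin{equation}\label{cacc}
\int Gb^4\zeta^2d\sigma\leq C(n)\int Gb^2|\nabla\zeta|^2d\sigma+o(1).
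\end{equation}

\emph{Step 3. The limit is flat.}
Suppose that $b(z_*)>0$ at some regular point $z_*$. Take $\zeta=\varphi^2\tau^l$, with $2l\geq q+m+4$. Here $\tau$ is a cut-off between $B_R$ and $B_{2R}$. The function $\varphi=\varphi(z)\in C^1_c(\mathcal U)$ takes values in $[0,1]$ and equals $1$ on a fixed neighborhood of $z_*$. By the dimension and area bounds in (K1), for each $R$ we can choose $\varphi$ so that $\limsup_j\int_{B_{2R}}|\nabla\varphi|^4d\sigma_j\leq R^{-4}$.

The integrand on the right of \eqref{cacc} is at most
\[
CGb^2\varphi^2\tau^{2l}|\nabla\varphi|^2+CR^{-2}Gb^2\varphi^4\tau^{2l-2}.
\]
By Young's inequality, the first term is absorbed by the left-hand side, up to $C|\nabla\varphi|^4$. The second term is absorbed where $b\tau\geq C'/R$, for $C'$ large. Elsewhere, by \eqref{pick}, it is at most $CR^{-2}(2R)^q(b\tau)^{q+m+2}\leq CR^{-m-4}$. By \eqref{upper},
\[
\limsup_{j\to\infty}\int Gb^4\zeta^2d\sigma_j\leq CR^{-4}.
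\]
Since $R$ is arbitrary, $W_j/K_j\to0$ in measure on a neighborhood of $(z_*,0)$. The $\sigma_j$-measure of this neighborhood stays bounded away from zero, which contradicts \eqref{big}.

Hence $b\equiv0$ and $F$ is a half-space. So $N_j\to e$ locally in measure, for some unit vector $e$.

\emph{Step 4. Conclusion.}
Set $\rho=\sqrt{1+|v|^2}$ and $f=\la v,e\ra/\rho$. On $S\cap B_1$ we have $|v-\xi|\leq2$, so $\alpha^2\rho^2$ is comparable to $1+\alpha^2$. Moreover, $f\to1$ in measure, and therefore also in measure with respect to $\tilde\sigma_j=(1+\alpha_j^2)\sigma_j$, by Step 1.

Let $\mathcal L=\divv_S(\alpha^2\nabla\,\cdot\,)$, and let $\mathbf n=(v,1)/\rho$. By \eqref{i3},
\[
\mathcal L\rho=\alpha^2\rho|\nabla\mathbf n|^2+\alpha\la v,DH\ra/\rho.
\]
Since $|\nabla f|\leq|\nabla\mathbf n|$, for $k\in[\frac12,1]$ we get $\mathcal L(\rho(k-f))\geq k\alpha^2\rho|\nabla f|^2-2\alpha$. Let now $G=(k-f)_+$, and let $\zeta$ be supported in $B_1$. Testing with $\rho G\zeta^2$ gives
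\[
k\int\alpha^2\rho^2G|\nabla G|^2\zeta^2d\sigma\leq\int\alpha^2\rho^2G^2|\nabla\zeta|^2d\sigma+2\int\alpha\rho G\zeta^2d\sigma.
\]
As $G\leq2$, it follows that
\[
\int|\nabla(G^{3/2}\zeta)|^2d\tilde\sigma\leq C\int_{\{f<k\}}(\zeta^2+|\nabla\zeta|^2)\,d\tilde\sigma.
\]
Let $k_i=0.95+0.01\cdot2^{-i}$ and $Y_i=\tilde\sigma(B_{r_i}\cap\{f<k_i\})$. By \eqref{wsob}, $Y_{i+1}^{2/p_0}\leq C32^iY_i$. For large $j$, the number $Y_0$ is small. By De Giorgi's iteration, $f\geq0.95$ on $S\cap B_{1/2}$. On this set we then have $|v|\geq3$, and so $W\geq|v|-2|z|\geq2$. This contradicts \eqref{pick}.
\end{proof}

\begin{proof}[Proof of the second estimate in Theorem \ref{ige}]
By the first estimate, on a slightly larger set, and after a fixed dilation, Proposition \ref{harnack} applies around every point of the graph over $\Om'$. Let $p,p'$ be the points over $z,z'$. Then $d:=d(p,p')\leq C|z-z'|^{1/2}$. We may assume that $\varrho=W(z)\geq W(z')$.

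If $\varrho\leq C(d+\eps)$, then $|\xi(z)-\xi(z')|\leq2\varrho\leq2C(d+\eps)$. Otherwise, let $r=\varrho/(2K)$. For the solution $u_{p,r}$, the functions $W$, $\alpha$ and $v$ are bounded on $B_1$. By \eqref{i3} and Lemma \ref{holder},
\[
|\xi(z)-\xi(z')|\leq Cr\big((d+\eps)/r\big)^{\gamma_0}\leq C(d+\eps)^{\gamma_0}.\qedhere
\]
\end{proof}

\section{Existence and regularity of $t$-graphs}\label{sec:ex}

\subsection{Riemannian approximation of minimizers}
From now on, $u$ refers to $\eps=0$. We keep the notation $\xi,W,\alpha,N,v$.

\begin{proposition}\label{approx}
Let $H\in\lip_{loc}(\Om)$ and let $u$ be an $H$-minimizer. Every point of $\Om$ is the center of a ball $U$ on which $u$ is the $C^1_{loc}$ limit of smooth solutions $u_j$ of \eqref{pmc}, with parameters $\eps_j\to0$ and with mollifications $H_j$ of $H$ as sources.
\end{proposition}
\begin{proof}
Let $\varphi_j$ be mollifications of $u$, and let $\eps_j\searrow 0$. Choose the radius $\rho$ of $U$ so that $\rho\sup_U|H_j|\leq1$, $|Du|(\partial U)=0$ and, along a subsequence, $\varphi_j\to u$ in $L^1(\partial U)$. Then $\int_U|D\varphi_j+X|\to|Du+X|(U)$.

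Let $u_j$ be given by (K4), with boundary datum $\varphi_j$, and set
\[
\Delta_j=\int_U\big(|D\varphi_j+X|-\la N_j,D\varphi_j+X\ra\big)dz\geq0.
\]
Test the equation with $\varphi_j-u_j$, and use $\la N_j,\xi_j\ra\geq|\xi_j|-\eps_j$. This gives
\begin{equation}\label{comp}
\int_U\big(|\xi_j|+H_ju_j\big)dz+\Delta_j\leq\int_U\big(|D\varphi_j+X|+H_j\varphi_j\big)dz+\eps_j|U|.
\end{equation}
Since $\int_U|u_j-\varphi_j|\leq\frac\rho{2n}\int_U|D(u_j-\varphi_j)|$, the sequence $u_j$ is bounded in $W^{1,1}(U)$. By Theorem \ref{ige}, a subsequence converges in $C^1_{loc}(U)$ to a function $\tilde u$.

Compare $u$ with the function equal to $u_j$ in $U$ and to $u$ outside $U$. We get
\[
|Du+X|(U)+\int_UHu\,dz\leq\int_U\big(|\xi_j|+Hu_j\big)dz+\int_{\partial U}|\varphi_j-u|\,d\mathcal H^{2n-1}.
\]
Together with \eqref{comp}, this shows that $\Delta_j\to0$. Now
\begin{equation}\label{wedge}
|\eta\wedge N|^2\leq2|\eta|\big(|\eta|-\la N,\eta\ra\big)\qquad\text{whenever }|N|\leq1.
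\end{equation}
Hence $(D\varphi_j+X)\wedge N_j\to0$ in $L^1(U)$. As $W_j$ is locally bounded, it follows that $D(\varphi_j-u_j)\wedge\xi_j\to0$ in $L^1_{loc}(U)$. By Lemma \ref{rigid}, $u-\tilde u$ is constant. We conclude by adding this constant to $u_j$.
\end{proof}

\subsection{Higher regularity at non-characteristic points}
In the next statement, either $\ell>1$ is not an integer, or $\ell=1$ and $\|\cdot\|_{C^\ell}$ stands for the Lipschitz norm.

\begin{proposition}\label{schauder}
Let $u$ be the limit in $C^1(U_1)$ of $1$-normalized solutions $u_j$, where $\eps_j\to0$ and the sources $H_j$ are mollifications of $H$. Assume that $\|H\|_{C^\ell}\leq K$ and that $K^{-1}\leq W_j\leq K$ on $S_j\cap B_1$. For every $s\in(0,\ell+1)$ there are a constant $C=C(n,K,\ell,s)$ and a polynomial map $\mathsf p$, of degree at most $s$ and with coefficients bounded by $C$, such that
\[
|v(z)-\mathsf p(z,u(z))|\leq C|z|^{s/2}\qquad\text{for }|z|\leq1/C.
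\]
\end{proposition}
\begin{proof}
\emph{Step 1. Expansions at the origin.}
After a unitary rotation, $N(0)=e_1$. By \eqref{i3} and Lemma \ref{holder}, $|v(p)-v(0)|\leq C\|p\|^{\gamma_0}$ on $S\cap B_{1/2}$. So, in a ball of controlled radius, $S$ is a $C^1$ graph $x_1=\varphi(\mathsf y)$ with bounded gradient over the hyperplane $\mathbb W=\{x_1=0\}$. On this part of $S$, the norms $\|p\|$ and $\|\mathsf y\|$ are comparable.

Polynomials will be functions of $\mathsf y$, and their degree is computed giving weight $2$ to $t$. We write $|\mathsf p|$ for the size of the coefficients of $\mathsf p$. For $s>0$, let $\ee^s$ be the class of functions on $S$ of the form $\mathsf p(\mathsf y)+O(\|\mathsf y\|^s)$, with $\deg\mathsf p<s$. For $s\leq0$, let $\ee^s$ be the class of bounded functions. All these memberships are meant with controlled constants. The classes $\ee^s$ are stable under products and under composition with smooth functions.

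If $Du\in\ee^s$, then $D\varphi\in\ee^s$. Integrating along segments from the origin gives $x_1\in\ee^{s+1}$. We have $x_1\in\ee^1$ and $Du=v+X$. Repeating this remark, we see that $v\in\ee^s$ implies $x_1\in\ee^{s+1}$ and $N,\alpha\in\ee^s$. If moreover $s\leq\ell$, then $H\in\ee^s$ and $DH\in\ee^{s-1}$.

Near the origin we have $\|\mathsf y\|\leq C|z|^{1/2}$, and we know that $v\in\ee^{\gamma_0}$. It therefore suffices to prove the following implication:
\begin{equation}\label{boot}
v\in\ee^s\text{ and }0<s\leq\ell\quad\Longrightarrow\quad v\in\ee^{s'}\text{ for every non-integer }s'\in(1,s+1).
\end{equation}

\emph{Step 2. The improvement step.}
Fix a component $g=v_i$, and let $k=\lfloor s'\rfloor$. Let $\mathsf a$ be the polynomial in the expansion of $a=\alpha^2$. Let $\mathcal DV$ denote the right-hand side of \eqref{i2} with $\eps=0$. For $\deg\mathsf p\leq k$, set
\[
e(\mathsf p)=\alpha\,\partial_iH-\mathcal D(\mathsf a\nh\mathsf p).
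\]
By Step 1, $e(\mathsf p)\in\ee^{s-1}$, with constant $C(1+|\mathsf p|)$. By \eqref{i1}--\eqref{i3}, the smooth approximations satisfy
\begin{equation}\label{lin}
\divv_S\big(a\nabla(g-\mathsf p)+\mathbf F\big)=e(\mathsf p),\qquad|\mathbf F|\leq C|\mathsf p|\,\|\mathsf y\|^s,
\end{equation}
up to errors in $\mathbf F$ and in $e(\mathsf p)$ which tend uniformly to zero with $\eps_j$. The only exception is the case $\ell=1$, where the right-hand side is merely bounded by $C(1+|\mathsf p|)$; this is all that we use when $s\leq1$. Define
\[
\Psi(r,\mathsf p)=\sup_{S\cap B_r}|g-\mathsf p|+r^2\operatorname*{ess\,sup}_{S\cap B_r}|e(\mathsf p)|.
\]

We claim that there are controlled constants $\theta\in(0,\frac14)$, $\bar r$ and $C_0$ with the following property. If $r\leq\bar r$, $1+|\mathsf p|\leq\lambda$ and $\Psi(r,\mathsf p)\leq\lambda r^{s'}$, then
\[
\Psi\big(\theta r,\ \mathsf p+\lambda r^{s'}\mathsf q\circ\delta_{1/r}\big)\leq\lambda(\theta r)^{s'}\qquad\text{for some $\mathsf q$ with }\deg\mathsf q\leq k\text{ and }|\mathsf q|\leq C_0.
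\]

We specify $\theta$ and $C_0$ below. Suppose that the claim fails along a sequence of data with radii $r_j\to0$. Dilate by $1/r_j$, and consider
\[
g_j=\frac{(g-\mathsf p)\circ\delta_{r_j}}{\lambda r_j^{s'}},\qquad e_j=\frac{e(\mathsf p)\circ\delta_{r_j}}{\lambda r_j^{s'-2}}.
\]
Both are bounded by $1$ on $B_1$. For each $j$, replace $u$ by a smooth approximation so close to it that all the resulting errors tend to zero with $j$.

The dilated graphs converge to $\mathbb W$, and their measures converge to the Lebesgue measure on $\mathbb W$. On them, $N\to e_1$ uniformly, while the rescaled functions $\alpha$ and $H$ tend uniformly to zero. Along a subsequence, the coefficient $a\circ\delta_{r_j}$ tends uniformly to a constant $a_0\in[K^{-2},K^2]$. The rescaled field $\mathbf F$ is $O(r_j^{s+1-s'})+o(1)$, so it tends to zero. If $s\leq1$, then $e_j\to e_\infty:=0$. If $s>1$, then $e_j$ is within $O(r_j^{s+1-s'})+o(1)$ of a polynomial of degree less than $s-1$. So a subsequence converges uniformly to such a polynomial $e_\infty$, with $|e_\infty|\leq1$ on $\mathbb W\cap B_1$.

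By Lemma \ref{holder}, a subsequence of $g_j$ converges uniformly on $B_{1/2}$ to a continuous function $g_\infty$ on $\mathbb W\cap B_{1/2}$. Testing \eqref{lin} with $g_j\zeta^2$ shows that $\nabla g_j$ is locally bounded in $L^2$. In the weak form of \eqref{lin} we may therefore replace $a$ by $a_0$ and $\nabla\zeta$ by $(\nh\zeta)^\top$, with an error $o(1)$. Integrating by parts and using \eqref{i2}, we find in the limit
\[
a_0\Delta_{\mathbb W}\,g_\infty=e_\infty\quad\text{in }\mathbb W\cap B_{1/2},\qquad\text{where }\Delta_{\mathbb W}=\sum_{l=2}^{2n}Z_l^2.
\]

Since $n\geq2$, the operator $\Delta_{\mathbb W}$ is hypoelliptic on $\mathbb W$ \cite{Hor}. Hence all derivatives of $g_\infty$ are controlled in $B_{1/4}$. Let $\mathsf q$ be the Taylor polynomial of $g_\infty$ of degree $k$. Then $|\mathsf q|\leq C_0$, and
\[
|g_\infty-\mathsf q|+\theta^2|e_\infty-a_0\Delta_{\mathbb W}\mathsf q|\leq C_0\theta^{k+1}\qquad\text{on }\mathbb W\cap B_\theta,
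\]
where $C_0$ is controlled and independent of $\theta$. We choose $\theta$ so that $4C_0\theta^{k+1}\leq\theta^{s'}$. The rescaled version of $e(\mathsf p+\lambda r_j^{s'}\mathsf q\circ\delta_{1/r_j})$ converges uniformly to $e_\infty-a_0\Delta_{\mathbb W}\mathsf q$. So the claim holds for large $j$, which is a contradiction.

\emph{Step 3. Iteration.}
Decrease $\bar r$ so that $C_0\sum_{l\geq0}(\theta^l\bar r)^{s'-k}\leq\frac12$. Start from $\mathsf p=0$, with a controlled $\lambda\geq2$ such that $\Psi(\bar r,0)\leq\lambda\bar r^{s'}$. The condition $1+|\mathsf p|\leq\lambda$ is then preserved at every step. At step $l$, the coefficients of degree $d$ change by at most $C_0\lambda(\theta^l\bar r)^{s'-d}$. So the polynomials converge, and their limit is an expansion of $g$ of order $s'$. This proves \eqref{boot}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
The statement is local, so we work in a ball compactly contained in the ball of Proposition \ref{approx}. There $u\in C^1$. By \eqref{ww} and Fatou's lemma, $1/W$ is locally integrable, so $|\mathcal C_u|=0$. Hence $N_j\to N$ almost everywhere, and $\divv N=H$ in the sense of distributions.

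Let $z_0\notin\mathcal C_u$. By Proposition \ref{harnack}, we can apply Proposition \ref{schauder} to the rescalings at $z_0$ with radius $r=c\,|\xi(z_0)|$. The constants do not depend on $z_0$. Scaling back, we get
\begin{equation}\label{final}
|\xi(z)-\xi(z_0)|\leq Cr^{1-\beta}|z-z_0|^\beta\qquad\text{for }|z-z_0|\leq c'|\xi(z_0)|.
\end{equation}
Here any $\beta<1$ is allowed if $H$ is Lipschitz, and $\beta=1$ is allowed if $H\in C^{1,\gamma}$.

Given two points $z,z_0$, we may assume that $|\xi(z)|\leq|\xi(z_0)|$. Either \eqref{final} applies, or $|\xi(z)-\xi(z_0)|\leq2|\xi(z_0)|\leq C|z-z_0|$. Thus $u\in C^{1,\beta}_{loc}$, which proves (i) and the $C^{1,1}$ bound in (ii).

Finally, let $H\in C^\ell_{loc}$ and $s<\ell+1$, with $s/2\notin\mathbb N$. Uniformly for $z_0$ in a compact subset of $\Om\setminus\mathcal C_u$, we have
\[
Du(z)=\mathsf p_{z_0}(z,u(z))+O(|z-z_0|^{s/2}),
\]
where the polynomials $\mathsf p_{z_0}$ have bounded degree and coefficients. Recall the characterization of H\"older spaces by polynomial approximation. It shows that, off $\mathcal C_u$, $u\in C^\tau_{loc}$ with $\tau\notin\mathbb N$ implies $Du\in C^{\min\{\tau,s/2\}}_{loc}$. By induction, $u\in C^{1+s/2}_{loc}(\Om\setminus\mathcal C_u)$. Taking $\ell=1+\gamma$ and $s>2$ completes (ii). Letting $\ell\to\infty$ gives (iii).
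\end{proof}

\subsection{Existence of classical solutions}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[Theorem 1.1]{PV}, we may assume that $\eps=0$ and $n\geq2$.

Assume \eqref{G}, and let $V$ be given by (K2). For $u\in BV_{loc}(\Om)$, define
\begin{equation}\label{GV}
\mathcal G_V(u)=\int_\Om\big(|Du+X|-\la V,Du+X\ra\big),
\end{equation}
the total mass of a non-negative measure. This functional is finite at $u=0$ and lower semicontinuous in $L^1_{loc}$. Since $V$ is continuous and $|V|<1$, it controls $|Du|$ on compact subsets. Hence a minimizing sequence, normalized by additive constants, is bounded in $BV_{loc}(\Om)$, and $\mathcal G_V$ has a minimizer. Since $\divv V=H$, this minimizer is an $H$-minimizer. By Theorem \ref{reg}, it is a classical solution.

Conversely, let $u$ be a classical solution. Let $A\subseteq\Om$ have finite perimeter, and let $g_j$ be as in (K3). For either sign,
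\begin{equation}\label{defect}
0\leq\int_\Om\big(|Dg_j|\pm\la N,Dg_j\ra\big)dz\longrightarrow P(A)\mp\int_AH\,dz.
\end{equation}
Hence $|\int_AH\,dz|\leq P(A)$. If equality holds, then $Dg_j\wedge N\to0$ in $L^1(\Om)$, by \eqref{wedge}. So $Dg_j\wedge\xi\to0$ in $L^1_{loc}(\Om)$, and $\chi_A$ is constant in $\Om$ by Lemma \ref{rigid}. This proves \eqref{G}.
\end{proof}

\section{Essential uniqueness}\label{sec:un}

\begin{proof}[Proof of Theorem \ref{uniq}]
Assume \eqref{GG}, and let $u$ and $u'$ be two solutions, with fields $N$ and $N'$. Let $g_j$ be given by (K3) for $A=\Om$. For one choice of the sign, the limit in \eqref{defect} vanishes for both solutions. Hence $\int_\Om|\la N-N',Dg_j\ra|\,dz\to0$.

We test $\divv(N-N')=0$ with $g_j\arctan(u-u')$, and use the identity
\[
\la N-N',\xi-\xi'\ra=\tfrac12(W+W')|N-N'|^2.
\]
By Fatou's lemma,
\begin{equation}\label{sameN}
N=N'\qquad\text{almost everywhere in }\Om.
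\end{equation}
Thus $D(u-u')\wedge\xi=0$, and $u-u'$ is constant by Lemma \ref{rigid}.

Assume now that \eqref{GG} fails. By (K2), there is a field $V$ with $\divv V=H$ and $|V|<1-\delta$. Let $V'=V+\delta e_1$. Let $u$ and $u'$ minimize the functionals $\mathcal G_V$ and $\mathcal G_{V'}$ of \eqref{GV}. Both are classical solutions.

Since $|\mathcal C_u|=0$, the function $s\mapsto\mathcal G_V(u+sx_1)$ is differentiable at $s=0$. Its derivative vanishes, so $\int_\Om\la N-V,e_1\ra\,dz=0$. The same holds for $N'$ and $V'$. Therefore $\int_\Om\la N'-N,e_1\ra\,dz=\delta|\Om|$, and $u-u'$ is not constant.
\end{proof}

\section{Sharpness of the results}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{sharp}(i)]
Let $s\in(0,1)$. Let $u^\eps$ solve \eqref{pmc} in $U_1$, with $H=0$ and boundary datum $sx_1y_1$. Constants are solutions, so $|u^\eps|\leq s$.

The problem is invariant under unitary rotations of $z'=(x_2,\dots,x_n,y_2,\dots,y_n)$. It is also invariant under $u\mapsto-u(-x,y)$ and $u\mapsto-u(x,-y)$. By uniqueness, $u^\eps$ depends only on $x_1$, $y_1$ and $|z'|$, and it is odd in $x_1$ and in $y_1$.

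For the function $sx_1y_1$, the left-hand side of \eqref{pmc} equals $2s(1-s^2)x_1y_1W^{-3}$. So, on $\{x_1>0,\,y_1>0\}$, this function is a subsolution, and $x_1y_1$ is a solution. By comparison, $sx_1y_1\leq u^\eps\leq x_1y_1$ on this part of $U_1$.

By Theorem \ref{ige} and \eqref{ww}, a sequence $u^{\eps_j}$ converges in $C^1_{loc}$ to a distributional solution $u$. It is a $0$-minimizer, and hence a classical solution by Theorem \ref{reg}. The estimates of Theorem \ref{ige} do not depend on $s$. Since $|u|\leq s$, it follows that $Du\to0$ locally uniformly as $s\to0$.

Set $\mathsf m(y)=\partial_{x_1}u(ye_{n+1})$ for $y\in[0,1)$. Then
\[
sy\leq\mathsf m(y)\leq y\qquad\text{and}\qquad\xi(ye_{n+1})=(\mathsf m(y)-y)e_1.
\]
Fix $s$ so small that $\mathsf m(\frac12)<\frac12$. Let $y_*$ be the largest $y\in[0,\frac12]$ with $\mathsf m(y)=y$.

Suppose that $u\in C^2(U_1)$. By symmetry, $D^2u(y_*e_{n+1})=\lambda D^2(x_1y_1)$, where $\lambda=\mathsf m'(y_*)$. We have $\lambda\geq s$ if $y_*=0$, and $\lambda=1$ if $y_*>0$. Let $y_j\searrow y_*$, and set $\varrho_j=y_j-\mathsf m(y_j)>0$ and $z_j=y_je_{n+1}+\varrho_je_1$. Then
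\[
\xi(z_j)/\varrho_j\to-e_1+(\lambda+1)e_{n+1}.
\]
In particular, $z_j\notin\mathcal C_u$ for large $j$. At $z_j$ the equation reads $|\xi|^2\Delta u=\la D^2u\,\xi,\xi\ra$. Dividing by $\varrho_j^2$ and passing to the limit gives $0=-2\lambda(\lambda+1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(ii)]
We use a curved strip, as in \cite{KP}. Let $\mathbf c(s)$ be a stadium curve in $\rr^2=\mathbb C$, made of two segments and two half circles of radius $2$. We parametrize it counterclockwise by arc length, with $\mathbf c'=e^{i\tau(s)}$ and total length $L$. Let $\Om$ be its open $1$-neighborhood. Then $|\Om|=2L=P(\Om)$, so \eqref{GG} holds for $H=1$.

Each $z\in\Om$ lies at distance $1$ from exactly two points $\mathbf c(s^\pm(z))$. The unit fields $N^\pm=z-\mathbf c(s^\pm(z))$ are of class $C^1$, and we label them so that $\pm\la N^\pm,\mathbf c'(s^\pm)\ra>0$. Differentiating $|N^\pm|^2=1$ gives $N^\pm=\la N^\pm,\mathbf c'\ra Ds^\pm$, and hence $\divv N^\pm=1$. The field $V=\frac12(N^++N^-)$ satisfies $|V|<1$ and $\divv V=1$. Arguing as in \eqref{defect},
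\[
P(A)-|A|\geq\int_\Om(1-|V|)\,d|D\chi_A|\qquad\text{for }A\subseteq\Om,
\]
which proves \eqref{G}.

We use the $C^1$ coordinates $(s,\vartheta)$ defined by $z=\mathbf c(s)+e^{i\vartheta}$, where $\phi:=\vartheta-\tau(s)\in(-\frac\pi2,\frac\pi2)$. In these coordinates,
\[
N^+=\cos\phi\,ds,\qquad dx\wedge dy=\cos\phi\,ds\wedge d\vartheta.
\]
So a form $\xi=WN^+$ satisfies $d\xi=dX$ if and only if
\begin{equation}\label{Wform}
W\cos\phi=k(s)-2\sin\phi\qquad\text{for some function }k.
\end{equation}

Let $M$ be the area enclosed by the inner boundary $\{\phi=\frac\pi2\}$. For the constant $k=2+2M/L$, we have $W>0$, and the closed form $\xi-X$ has zero period. This produces a $C^1$ distributional solution whose field is $N^+$. The proof of \eqref{sameN} does not use $n\geq2$, nor second derivatives. Hence every classical solution has $N=N^+$ and satisfies \eqref{Wform}.

Let $s_0$ be a point where $\tau'$ jumps. By \eqref{Wform}, the arc $\{s=s_0\}$ contains at most one characteristic point. Near its other points, $W$ is of class $C^1$. Differentiate $k=W\cos\phi+2\sin\phi$ in $s$, for fixed $\vartheta$, on both sides of $s_0$. We find that the jump of $k'$ equals the jump of $\tau'$ multiplied by
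\[
W\sin\phi-2\cos\phi=\frac{k(s_0)\sin\phi-2}{\cos\phi}.
\]
This quantity is not constant on any interval of values of $\phi$, whereas the jump of $k'$ does not depend on $\phi$. So there is no classical solution.
\end{proof}

\section{Proofs of the statements in Sections \ref{sec:pre} and \ref{sec:geo}}\label{sec:proofs}

\begin{proof}[Proof of Lemma \ref{hodge}]
For $0<a<Q$, a \emph{kernel of type $a$} is a function which is smooth off the origin and homogeneous of degree $a-Q$. The operator $\Delta_\hh=\sum Z_i^2$ has a fundamental solution $\Gamma$ of type $2$, and the convolution of two kernels of type $1$ has type $2$ \cite{Fol}.

Let $\tilde Z_i$ be the right-invariant field which agrees with $Z_i$ at the origin, so that $(Z_i\lambda)*K=\lambda*\tilde Z_iK$. The kernel $K_i=\tilde Z_i\Gamma$ has type $1$, and $\Delta_\hh(\lambda*K_i)=Z_i\lambda$.

Set $\psi=\sum_{i\geq1}\mu_i*K_i$, $\mathcal R_l=\mu_l-Z_l\psi$ and $\mathcal R_0=\mu_0-T\psi$. The bound on $\psi$ is clear. The distributions $\mathcal R_l$ and $\mathcal R_0$ are smooth outside a compact set and vanish at infinity. They satisfy $\sum_{i\geq1}Z_i\mathcal R_i=0$, and they produce the same $\beta_{ik}$ and $\beta_{i0}$ as the measures $\mu_l$. Hence, with sums over $1\leq i\leq2n$,
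\begin{align*}
\Delta_\hh\mathcal R_0&=\textstyle\sum_iZ_i(\beta_{i0}+T\mathcal R_i)=\sum_iZ_i\beta_{i0},\\
\Delta_\hh\mathcal R_l&=\textstyle\sum_iZ_i(\beta_{il}+Z_l\mathcal R_i+c_{il}\mathcal R_0)=\sum_i\big(Z_i\beta_{il}-c_{il}\beta_{i0}+2c_{il}Z_i\mathcal R_0\big).
\end{align*}
By hypoellipticity and the maximum principle, each of these equations has only one solution vanishing at infinity. Therefore $\mathcal R_0=\sum_k\beta_{k0}*K_k$, which gives the bound on $\mathcal R_0$.

Since $n\geq2$, for every $k$ we can choose $i\leq n$ with $k\notin\{i,n+i\}$. The commutation relations then give
\[
2\beta_{k0}=Z_i\beta_{n+i,k}+Z_{n+i}\beta_{ki}+Z_k\beta_{i,n+i}.
\]
So $\Delta_\hh\mathcal R_l$ is a linear combination of terms of the form $Z_a\beta$ and $Z_a((Z_b\beta)*K_c)$, where $\beta$ is one of the measures $\beta_{ik}$ with $i,k\geq1$. Consequently, $\mathcal R_l$ is the corresponding combination of the functions $\beta*K_a$ and $\beta*\tilde Z_b(K_c*K_a)$. All these kernels have type $1$, which gives the bound on $\mathcal R_l$.
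\end{proof}

\begin{proof}[Proof of \eqref{i1}--\eqref{i5}]
The gradient of $z\mapsto\zeta(z,u(z))$ is $\nh\zeta+(T\zeta)\xi$. Moreover, $\Pi\xi=\eps^2\alpha N$, so $|\xi^\top|\leq\eps$. This proves \eqref{i1}.

Write $\mathsf U=D^2u$. Then
\[
D\xi=\mathsf U+J,\qquad DW=(\mathsf U-J)N,\qquad DN=\alpha\Pi(\mathsf U+J).
\]
It follows that
\[
\divv(W\Pi)=DW-H\xi-(\mathsf U+J)N=-H\xi-2JN.
\]
Together with the formula for the gradient of a restriction, this gives \eqref{i2}. Since $\partial_k\xi=Dv_k$, we have $\partial_kN=\alpha\Pi Dv_k$. Taking the divergence gives \eqref{i3}.

Next, $(DN)N=\Pi Dw+2\alpha JN$, and $\divv((DN)N)=\tr((DN)^2)+\la N,DH\ra$. We compute the three terms:
\begin{gather*}
\divv(\Pi Dw)=\Delta_Sw-|\nabla w|^2,\\
\divv(2\alpha JN)=\divv(2\alpha^2J\xi)=-4n\alpha^2-4\alpha\la JN,\nabla w\ra,\\
\tr((DN)^2)=\alpha^2\tr(\Pi\mathsf U\Pi\mathsf U)+\alpha^2\tr(\Pi J\Pi J)=h^2+(2|N|^2-2n)\alpha^2.
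\end{gather*}
This proves \eqref{i4}.

Finally, $D\nu$ is symmetric and $\Pi J\Pi$ is antisymmetric. Hence
\[
\sum_i\la\nabla N_i,\nabla\nu_i\ra=\alpha\tr(\Pi\mathsf U\Pi\,D\nu)\leq h|D\nu|,
\]
which implies \eqref{i5}.
\end{proof}

\end{document}
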